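\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\df}{def}

\title{Polynomial-size vertex multicut-mimicking networks\\
and a polynomial Turing kernel for Vertex Multiway Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Representative sets in linear matroids show that a graph with $k$ terminals can be
reduced to $k^{O(s)}$ vertices while preserving the cost of separating the terminals
into any $s$ parts by vertex deletion. Removing the dependence on $s$ is the main
structural obstacle in the kernelization of \textsc{Multiway Cut}. The best known
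bounds are quasi-polynomial, due to Wahlstr\"om for edge cuts and to Eiben, Sharma
and Wahlstr\"om for vertex cuts.

We prove a polynomial bound for vertex cuts. Every undirected graph with $k$ terminals
has a set of $k^{O(1)}$ vertices that contains a minimum vertex multicut for every
set of requests between terminals. Such a set can be found in deterministic polynomial
time using NP-queries of size $k^{O(1)}$. Consequently, \textsc{Vertex Multiway Cut},
with any number of undeletable terminals, has a polynomial Turing kernel parameterized
by the solution size. So does \textsc{Vertex Multicut} parameterized by the solution
size and the number of requests. Whether these problems have polynomial many-one
kernels remains open.
\end{abstract}

\section{Introduction}

A \emph{gammoid} is a matroid on the vertices of a graph, in which a set is independent
if it can be reached from a fixed set of sources by vertex-disjoint paths. Gammoids are
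linear~\cite{Mason}, so questions about cuts can be attacked by counting dimensions.
Kratsch and Wahlstr\"om~\cite{KW} combined this fact with the representative sets
theorem of Lov\'asz~\cite{Lovasz} and obtained polynomial kernels for a range of graph
separation problems. Wahlstr\"om~\cite{W24} later extended representative sets to linear
delta-matroids, including those arising from packings of paths between distinct
terminals. Eiben, Koana and Wahlstr\"om~\cite{EKW} developed the algorithmic side of
this theory, and ended by asking what more such methods can do for kernelization.

\paragraph*{Multiway cuts.}
The best-known problem left open by the method is \textsc{Vertex Multiway Cut}: given
an undirected graph, a set of terminals and an integer $p$, can one delete at most $p$
non-terminal vertices so that no two terminals remain connected? With $s$ terminals
there is a kernel with $O(p^{s+1})$ vertices~\cite{KW}. The exponent grows with $s$
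because the proof uses one tensor factor for each part of the solution.

Wahlstr\"om~\cite{W22} isolated the underlying question: how large must a graph be in
order to mimic a given graph on all partitions of its terminals? For edge cuts and
terminals of total degree $k$, he proved that $k^{O(\log k)}$ edges suffice, and asked
whether $k^{O(1)}$ edges do. He also gave a randomized polynomial-time construction of
size $k^{O(\log^3k)}$, improved to $k^{O(\log^2k)}$ by Anand et al.~\cite{ALLS}. Very
recently, Eiben, Sharma and Wahlstr\"om~\cite{ESW} obtained networks of quasi-polynomial
size in the more general setting of vertex cuts. We show that the right bound for vertex
cuts is polynomial.

\subsection{Multicut-covering sets}

A \emph{terminal network} is an undirected graph $G$ with a set $T\subseteq V(G)$ of
terminals. Let $D\subseteq T$ and let $R$ be a set of pairs from $T\setminus D$, called
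\emph{requests}. A \emph{multicut} for $(D,R)$ is a set $X\subseteq V(G)\setminus D$,
which may contain terminals, such that no component of $G-D-X$ contains both members of
a request. A set of vertices is \emph{multicut-covering} if it contains $T$ and a minimum
multicut for every $(D,R)$.

\begin{theorem}\label{thm:cover}
There is an absolute constant $c$ such that every terminal network with $k\ge2$ terminals
has a multicut-covering set of at most $k^c$ vertices.
\end{theorem}

To \emph{bypass} a vertex is to make its neighborhood a clique and then delete it.
Bypassing all vertices outside a multicut-covering set gives a \emph{multicut-mimicking
network}, that is, a graph with the same minimum multicut sizes as $G$. Undeletable
terminals are handled by using their neighbors as terminals, and the bound is then
polynomial in their total degree.

\paragraph*{The method.}
As in~\cite{KW,W22}, we bound the number of vertices $v$ that lie in every optimal
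solution $X$ of some instance. The starting point is a special case. Suppose that each
vertex of $X$ receives two paths from the terminals, through different components of
$G-X$, and that all these paths are otherwise disjoint. Then one quadratic map replaces
all but two of the tensor factors, however many components there are. We call the number
of missing paths the \emph{defect}.

We remove the defect by adding terminals. A count of dimensions shows that it can be
halved, and that the problem then breaks into subproblems in which few boundary vertices
lie outside $X$. There are $\log k$ halvings, so a loss of $k^{O(1)}$ for each would only
give a quasi-polynomial bound. Our counts therefore involve only \emph{ratios} of
dimensions. The remaining obstacle is that boundary vertices in $X$ accumulate and keep
these ratios large. We show that the boundary of a subproblem is relevant to only a few
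of its descendants, and charge the extra cost to that subproblem. The charges telescope.

\subsection{Turing kernels}

A \emph{polynomial Turing kernel} decides a parameterized problem in polynomial time,
using an oracle for instances of the same problem whose size is polynomial in the
parameter; see Hermelin et al.~\cite{HKSWW}.

\begin{theorem}\label{thm:turing}
A multicut-covering set of size $k^{O(1)}$ can be computed in deterministic polynomial
time using queries of size $k^{O(1)}$ to a language in NP. The following problems have
deterministic polynomial Turing kernels:
\begin{itemize}
\item \textsc{Vertex Multiway Cut}, parameterized by the solution size;
\item \textsc{Vertex Multicut}, with deletable or undeletable terminals, parameterized
by the solution size plus the number of requests.
\end{itemize}
\end{theorem}

We do not know how to eliminate the queries, and we make no claim about many-one kernels.

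\subsection{Further related work}

Kundu et al.~\cite{DFVS} recently showed that \textsc{Directed Feedback Vertex Set} is
WK[1]-hard, so it has no polynomial Turing kernel unless every problem in WK[1] has one.
Under the same assumption, Theorem~\ref{thm:turing} excludes such a hardness result for
\textsc{Vertex Multiway Cut}. On planar graphs the latter problem has a polynomial
kernel~\cite{JPvL}.

Several of our ingredients are known. The connection between essential vertices and
linkages (Lemma~\ref{lem:essential}) follows~\cite{KW,W22}. Encoding terminal classes by
distinct lines in a plane comes from the linear representation of Mader's path packing
problem~\cite[Chapter~73]{Schrijver}; see~\cite{W24} for the associated delta-matroid.
Lemma~\ref{lem:skew} is the triangular argument behind the skew two-families
theorem~\cite{Lovasz,Frankl}. Koana and Kumabe~\cite{KK} also count large increments of
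dimension in tensor products, in their derandomization of cut covering. The search in
Section~\ref{sec:kernel} follows the scheme of recursive understanding~\cite{CCHPP}.

\paragraph*{Organization.}
Section~\ref{sec:background} collects the linear algebra. Section~\ref{sec:cert}
introduces certificates and their defect. Section~\ref{sec:refine} proves the refinement
step, and Section~\ref{sec:count} iterates it. Section~\ref{sec:kernel} derives the two
theorems, and Section~\ref{sec:conclusion} lists open questions.

\paragraph*{Preliminaries.}
We write $N(U)$ for the set of vertices outside $U$ with a neighbor in $U$, and
$N[U]=U\cup N(U)$. The \emph{nullity} of a family of vectors is its size minus its rank.
Thresholds such as $d$, $\sigma$ and $\eta$ are positive reals, possibly smaller than one.
All constants are absolute, and logarithms have base two. We repeatedly use the following
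\emph{grouping rule}: items of total weight at most $m$ can be divided into at most
$2m/\theta+1$ groups, each of which is a single item or has weight at most $\theta$.
To see this, merge groups of weight at most $\theta/2$ while two of them exist.

\section{Background on gammoids and tensors}\label{sec:background}

Let $\Sigma$ and $C$ be disjoint vertex sets. A \emph{$\Sigma$-path} starts in $\Sigma$
and has all its other vertices, if any, in $C$. A set is \emph{linked} if it is the set of
ends of disjoint $\Sigma$-paths. Let $\F$ be the field of rational functions over
$\mathbb Q$ in variables $z_{uw}$, one for each ordered pair of adjacent vertices. Define
vectors in $\F^\Sigma$ by
\[
 g_s=e_s\quad(s\in\Sigma),\qquad
 g_w=\sum_{u\in N(w)\cap(C\cup\Sigma)}z_{uw}\,g_u\quad(w\in C).
\]
Every principal submatrix of this linear system becomes an identity matrix at $z=0$, and
so is invertible. We call the solution the \emph{representation of $(\Sigma,C)$}, and
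write $\spn U$ for the span of the $g_u$ with $u\in U\cap(C\cup\Sigma)$. Let
$\epsilon_1,\epsilon_2$ be the standard basis of $\F^2$.

\begin{lemma}\label{lem:rep}
The representation has the following properties.
\begin{enumerate}[(a)]
\item If $U\subseteq C$, then $\spn U\subseteq\spn{N(U)}$.
\item The vectors of a linked set are independent.
\item Let $\Sigma_1\subseteq\Sigma$ and $U\subseteq C$, and let $\lambda_s\in\mathbb Q$
for $s\in\Sigma_1$. Suppose that each $x\in U$ is the end of two $\Sigma$-paths, starting
at $s,s'\in\Sigma_1$ with $\lambda_s\ne\lambda_{s'}$, and that all these paths are disjoint
apart from the common end of each pair. Then the following vectors are independent:
\[
 e_s\otimes(\epsilon_1+\lambda_s\epsilon_2)\quad(s\in\Sigma_1),\qquad
 g_x\otimes\epsilon_j\quad(x\in U\cup(\Sigma\setminus\Sigma_1),\ j=1,2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), solve the equations indexed by $U$. For (b) and (c), set $z_{uw}=1$ along the
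paths and $z_{uw}=0$ elsewhere. The system becomes unitriangular, so the specialization is
defined, and it suffices to prove independence after specializing. In (b) we get distinct
unit vectors. In (c) we get $g_x=e_s+e_{s'}$. The four vectors belonging to $s,s',x$ form a
basis of $\spn{\{s,s'\}}\otimes\F^2$, since $\lambda_s\ne\lambda_{s'}$. Different vertices
$x$ use disjoint pairs of sources.
\end{proof}

The next lemma provides the quadratic maps.

\begin{lemma}\label{lem:quad}
Let $(y_s)$ be a finite family of vectors in an $\F$-space $\overline V$, divided into
classes. Give each class $A$ a scalar $\lambda_A$, and let $V_A$ be its span. Suppose that
the vectors $t_s=y_s\otimes(\epsilon_1+\lambda_A\epsilon_2)$, where $A$ is the class of
$s$, have nullity at most $n$. Let $W\subseteq\overline V$ have dimension $r\ge1$.

Then the classes have non-negative integer weights, of total at most $n+2r$, with the
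following property. For each set $I$ of classes of total weight at most $r/4$, there is a
linear map on $\overline V\otimes\overline V$ that vanishes on $V_A\otimes V_A$ for all
$A\in I$ and has rank at least $r^2/8$ on $W\otimes W$.
\end{lemma}
\begin{proof}
Choose a maximal subfamily of the $t_s$ that is independent modulo $W\otimes\F^2$. It omits
at most $n+2r$ vectors. The weight of a class is its number of omitted vectors.

Let $L$ be the span of the $t_s$ from the classes in $I$. Then $L\cap(W\otimes\F^2)$ has
dimension at most $r/4$, so it lies in $W_0\otimes\F^2$ for some $W_0\subseteq W$ of
dimension at most $r/2$. Let $W'$ be a complement of $W_0$ in $W$. The quotient map $\pi$
modulo $L$ is injective on $W'\otimes\F^2$. Consider the map
\[
 y\otimes y'\longmapsto
 \pi(y\otimes\epsilon_1)\wedge\pi(y'\otimes\epsilon_2)
 +\pi(y'\otimes\epsilon_1)\wedge\pi(y\otimes\epsilon_2).
\]
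For $y\in V_A$ and $A\in I$ we have
$\pi(y\otimes\epsilon_1)=-\lambda_A\pi(y\otimes\epsilon_2)$, so the map vanishes on
$V_A\otimes V_A$. Its image on $W'\otimes W'$ is isomorphic to the space of symmetric
tensors in $W'\otimes W'$, which has dimension at least $r^2/8$.
\end{proof}

\begin{lemma}\label{lem:skew}
Let $M_1,\dots,M_t$ be subspaces of an $n$-dimensional space. Suppose that for every $i$
some linear map has rank at least $\theta>0$ on $M_i$ and vanishes on all $M_j$ with $j>i$.
Then $t\le n/\theta$.
\end{lemma}
\begin{proof}
Adding $M_i$ to $\sum_{j>i}M_j$ increases the dimension by at least $\theta$.
\end{proof}

\section{Certificates, defect and holes}\label{sec:cert}

Fix a terminal network $(G,T)$ with $k\ge2$ terminals. Given $X\subseteq V(G)$, a vertex
is \emph{live} if it is not in $X$. The \emph{cells} of $X$ are the vertex sets of the
components of $G-X$, together with the empty set.

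A \emph{certificate} is a pair $(X,v)$ with $v\in X\setminus T$ such that, for every cell
$A$, there are $|X\setminus T|+1$ paths as follows. They start in $T\setminus(X\cup A)$ and
meet $X$ only in their last vertex. Two of them end in $v$, one ends in each other vertex
of $X\setminus T$, and they are otherwise disjoint. Note that $|X|<k$. We call $v$
\emph{certified} if it has a certificate.

\begin{lemma}\label{lem:essential}
If a non-terminal $v$ lies in every minimum multicut for some $(D,R)$, then $v$ is
certified.
\end{lemma}
\begin{proof}
Let $X$ be the union of $D$ and a minimum multicut, and let $A$ be a cell. Delete
$A\cup(X\cap T)$ from $G$, make the vertices of $X\setminus T$ sinks, and add a sink $v'$
with the same in-neighbors as $v$. If the required paths do not exist, Menger's theorem
gives an inclusion-minimal set $B$ of size at most $|X\setminus T|$ that meets all paths
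from $T\setminus(X\cup A)$ to the sinks. By minimality, $B$ contains both or neither of
$v$ and $v'$.

Let $X'=((X\cap T)\setminus D)\cup(B\setminus\{v'\})$. Suppose a path joins a requested
pair in $G-D-X'$. Its ends lie in different cells, so one of them is outside $A$. The
subpath from this end to the first vertex of $X$ avoids $B$, a contradiction. Thus $X'$
is a multicut. It is either smaller than $X\setminus D$, or no larger and avoids $v$. Both
are impossible.
\end{proof}

Our main task is to prove the following.

\begin{theorem}\label{thm:cert}
There is an integer $c_0$ such that every terminal network with $k\ge2$ terminals has at
most $k^{c_0}$ certified vertices.
\end{theorem}

Certificates can be restricted to any part of the graph.

\begin{lemma}\label{lem:local}
Let $(X,v)$ be a certificate, $A$ a cell, and $Y\subseteq V(G)\setminus T$. There are
disjoint paths from $N(Y)\setminus(X\cup A)$ to all vertices of $X\cap Y$, with interiors
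in $Y\setminus X$. In particular,
\[
 |X\cap Y|\le|N(Y)\setminus(X\cup A)|.
\]
If $v\in Y$, there is also a second such path to $v$, otherwise disjoint from them, and
$Y$ has live neighbors in two different cells.
\end{lemma}
\begin{proof}
Start each path of the certificate that ends in $Y$ at its last vertex outside $Y$. For
the last assertion, take $A=\emptyset$ to find a live neighbor, and then let $A$ be the
cell of that neighbor.
\end{proof}

Fix a certificate and a set $Y\subseteq V(G)\setminus T$. A \emph{double linkage} in $Y$
is a family of paths from $N(Y)\setminus X$ to $X\cap Y$ that have interiors in
$Y\setminus X$ and are disjoint outside $X$. At most two paths may end in a vertex, and two
paths with the same end must run through different cells. The \emph{defect} $\df(Y)$ is
$2|X\cap Y|$ minus the maximum size of a double linkage. Lemma~\ref{lem:local} gives
$\df(Y)\le|X\cap Y|$. Shortening paths shows that
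\[
 \df(Y')\le\df(Y)\qquad\text{whenever }Y'\subseteq Y.
\]

Large defect is witnessed by a cut. Consider sets $Q\subseteq X\cap Y$,
$P\subseteq Y\setminus X$ and $B\subseteq N[Y]\setminus(X\cup P)$ with
$N(P)\subseteq X\cup B$. For a cell $A$, put
\[
 Q_A=\{x\in Q: x\text{ has a neighbor in }A\setminus(P\cup B)\},\qquad
 w_A=|B\cap A|+|Q_A|.
\]
We call $(P,Q,B)$ a \emph{$\sigma$-hole in $Y$} if $\sum_Aw_A\le2|Q|-\sigma$. It is then
also a $\sigma$-hole in every superset of $Y$ that avoids $T$, and $|B|\le2|Q|$.

\begin{lemma}\label{lem:hole}
If $\df(Y)\ge\sigma$, then there is a $\sigma$-hole in $Y$. Every $\sigma$-hole satisfies
$|Q|-w_A\ge\sigma$ for every cell $A$.
\end{lemma}
\begin{proof}
Double linkages correspond to integral flows in the following network. The sources are
the live vertices of $N(Y)$. Live vertices of $N[Y]$ have capacity one, and have arcs to
their neighbors in $Y\setminus X$. For each $x\in X\cap Y$ and each cell $A$, the neighbors
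of $x$ in $A$ feed a node $(x,A)$ of capacity one. This node feeds $x$, a sink of capacity
two.

Take a minimum node cut. Let $B$ be the set of live vertices in it, let $Q$ be the set of
sinks not in it, and let $P$ consist of the vertices of $Y\setminus(X\cup B)$ that it
separates from the sources. Then $N(P)\subseteq X\cup B$, and the cut contains $(x,A)$
whenever $x\in Q_A$. Hence $\sum_Aw_A\le2|Q|-\df(Y)$.

For the second assertion, take the paths of the certificate for $A$ that end in $Q$. Each
runs through a cell $A'\ne A$ and starts outside $P$. So it meets $B\cap A'$ or ends in
$Q_{A'}$. Therefore $|Q|\le\sum_{A'\ne A}w_{A'}\le2|Q|-\sigma-w_A$.
\end{proof}

We finish the section with the case of defect zero. For $v\in Y\setminus S$, let $C_S(v)$
denote the vertex set of the component of $G[Y]-S$ containing $v$. The set $Y$ will always
be clear from the context.

\begin{lemma}\label{lem:zero}
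Let $S\subseteq Y\subseteq V(G)\setminus T$ and $m=|N(Y)\cup S|$. At most $k^2m^6$ vertices
$v\in Y\setminus S$ have a certificate with $\df(C_S(v))=0$.
\end{lemma}
\begin{proof}
We first count the components of $G[Y]-S$ that contain a certified vertex. Repeatedly
choose one, with a certificate $(X,v)$, and discard the fewer than $k$ components that meet
$X$. The chosen component has two neighbors in different cells, and no remaining component
is adjacent to both. So there are at most $m^2$ choices and at most $km^2$ such components.

Now fix a component $C$, and take the representation of $(\Sigma,C)$ with $\Sigma=N(C)$.
Let $(X,v)$ be a certificate with $v\in C$ and $\df(C)=0$. Put
$U_A=\spn{(\Sigma\cap A)\cup X}$. By Lemma~\ref{lem:rep}(a), $\spn{N[u]}\subseteq U_A$ for
every $u\in A\cap C$. On the other hand, $\spn{N[v]}\not\subseteq U_A$ for every $A$: stop
the second path to $v$ in Lemma~\ref{lem:local} one vertex early, and apply
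Lemma~\ref{lem:rep}(b).

Give the cells distinct rational numbers $\lambda_A$. Apply Lemma~\ref{lem:quad} to the
images of the live sources in $\overline V=\F^\Sigma/\spn X$, with the cells as classes and
with $W$ a line in the image of $\spn{N[v]}$. By Lemma~\ref{lem:rep}(c) we may take $n=0$,
so at most two cells have positive weight. Take the tensor product of the quadratic map
for all cells of weight zero with the quotient maps modulo $U_A$ for the other cells. Pad
it with identity maps to a map on $(\F^\Sigma)^{\otimes4}$. This map is non-zero on
$\spn{N[v]}^{\otimes4}$ and vanishes on $\spn{N[u]}^{\otimes4}$ for all $u\in C\setminus X$.
Repeatedly choose such a vertex $v$ and discard the vertices of $X$. By
Lemma~\ref{lem:skew} there are at most $m^4$ choices, so $C$ contributes at most $km^4$
vertices.
\end{proof}

\section{Refining a zone}\label{sec:refine}

A \emph{zone} consists of a set $Y\subseteq V(G)\setminus T$, a \emph{budget} $b$, and a
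family $\cC$ of certificates $(X,v)$ with $v\in Y$ and $|N(Y)\setminus X|\le b$. These
certificates satisfy $\df(Y)\le|X\cap Y|\le b$.

In the following lemma, $Z$ is a set of vertices used as sources, and $H$ is a set of
vertices that we ignore. The bounds depend on $|Z|$ through a ratio, and do not depend on
$|H|$.

\begin{lemma}[Refinement]\label{lem:refine}
There is a constant $c_1$ with the following property. Let $(Y,b,\cC)$ be a zone, and let
$H$ and $Z$ be disjoint sets with $N(Y)\subseteq H\cup Z$. Let $\sigma\le d$ and
$K\ge\max\{|Z|,b,2\sigma\}$. Suppose that for every $(X,v)\in\cC$ we have
$v\notin H\cup Z$, and that $C=C_{H\cup Z}(v)$ has defect at most $d$ and fewer than
$\sigma/3$ live neighbors in $H$.

Then there are a set $S\subseteq Y$ with $|S|\le\sigma(K/\sigma)^{c_1}$ and a list $\cL$ of
at most $(K/\sigma)^{c_1}$ components of $G[Y]-H-Z$ as follows. For every $(X,v)\in\cC$
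with $v\notin S$, the set $C'=C_{H\cup Z\cup S}(v)$ has defect less than $\sigma$, or all
of the following hold:
\begin{enumerate}[(i)]
\item $C\in\cL$;
\item $C'$ has fewer than $\sigma$ live neighbors in $Z$;
\item $|X\cap C'|\le5d$;
\item in the graph induced by $N[C]\setminus H$, some set of fewer than
$d+|X\cap(N[C]\setminus H)|$ vertices meets every path from $N(C)\setminus H$ to $C'$.
\end{enumerate}
If $\sigma\ge b/128$, then $C'$ always has defect less than $\sigma$.
\end{lemma}
\begin{proof}
We build $S$ in two phases. At each moment, the \emph{current component} of a certificate
with $v\notin S$ is $C_{H\cup Z\cup S}(v)$.

\paragraph*{First phase.}
Suppose some certificate has a current component that, for every cell $A$, has at least
$\sigma/3$ live neighbors in $Z\setminus A$. Then add $X\cap Y$ to $S$, and repeat. At least
$(\sigma/3)^2$ ordered pairs of neighbors of this component in $Z$ lie in different cells.
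No later current component is adjacent to both members of such a pair, since it is
connected and avoids $X$. So there are at most $9(K/\sigma)^2$ rounds, each adding at most
$b$ vertices.

Let $\cL$ consist of the components of $G[Y]-H-Z$ that now contain at least $\sigma/3$
vertices of $S$. Then $|\cL|\le27(K/\sigma)^3$. Consider a certificate with $v\notin S$ and
$C\notin\cL$. Outside one cell, its current component has fewer than $\sigma/3$ live
neighbors in each of $Z$, $H$ and $S\cap C$. By Lemma~\ref{lem:local} it contains fewer
than $\sigma$ vertices of $X$, so its defect is less than $\sigma$. This settles (i).

\paragraph*{Second phase.}
We treat each $C\in\cL$ separately. Let $\Sigma=N(C)\setminus H\subseteq Z$, and take the
representation of $(\Sigma,C)$ in $V=\F^\Sigma$. For a certificate with current component
$C'\subseteq C$, let $r$ be the dimension of the image of $\spn{N[C']}$ in $V/\spn X$. Call
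the certificate \emph{active} if $\df(C')\ge\sigma$ and at least one of the following
holds:
\[
 (\alpha)\ \ \sigma\ge b/128;\qquad
 (\beta)\ \ r\ge d;\qquad
 (\gamma)\ \ C'\text{ has at least $\sigma$ live neighbors in }Z.
\]
While there is an active certificate, choose one together with a $\sigma$-hole $(P,Q,B)$
in its current component, so that $|P\cup Q|$ is minimum over all such choices. Add
$(X\cup B)\cap C$ to $S$. This adds at most $3b$ vertices, including $v$.

Consider one round, with current component $C'$. For each cell $A$ of the chosen
certificate, put
\[
 U_A=\spn{(\Sigma\cap A)\cup(X\setminus Q)\cup(B\cap A)\cup Q_A}.
\]
We establish two facts about these spaces.

First, let $C''$ be the current component chosen in any later round. Then
\begin{equation}\label{eq:later}
 C''\subseteq A\quad\text{and}\quad\spn{N[C'']}\subseteq U_A
 \qquad\text{for some cell $A$ of $X$.}
\end{equation}
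Indeed, $C''$ is connected and avoids $X\cup B$, so it lies inside $P$ or is disjoint from
$P$. The conditions for being active persist when the current component is enlarged. Thus
the later certificate and its hole were available in the present round. Since
$Q\ne\emptyset$, minimality excludes $C''\subseteq P$. Hence $C''$ lies in
$(A\cap C)\setminus(P\cup B)$ for some $A$. Every neighbor of this set in $C\cup\Sigma$ is
among the generators of $U_A$, so Lemma~\ref{lem:rep}(a) gives~\eqref{eq:later}.

Second, for every cell $A$,
\begin{equation}\label{eq:corank}
 \text{the image of }\spn Q\text{ in }V/U_A\text{ has dimension at least }2\sigma/3.
\end{equation}
To see this, apply Lemma~\ref{lem:local} to $C$ and $A$. Fewer than $\sigma/3$ of the paths
start in $H$. By Lemma~\ref{lem:rep}(b), the vectors of $\Sigma\cap A$ and
$X\cap(C\cup\Sigma)$ together have nullity less than $\sigma/3$. The dimension in question
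is therefore at least $|Q|-\sigma/3-w_A$, and Lemma~\ref{lem:hole} gives~\eqref{eq:corank}.

Assign to each round one of the conditions $(\alpha)$, $(\beta)$, $(\gamma)$ that it
satisfies. We count the three types separately using Lemma~\ref{lem:skew}. Put
$\Delta=2305$.

\paragraph*{Rounds of type $(\alpha)$.}
Take the paths of Lemma~\ref{lem:local} for $C$ and the empty cell, one to each vertex of
$X\cap C$. Give $A$ the weight $w_A$ plus the number of these paths that start in $A$. The
total weight is at most $3b\le384\sigma$. The grouping rule with $\theta=\sigma/3$ gives at
most $\Delta$ groups. For a group $I$ of weight at most $\sigma/3$, discard the paths that
start in $H$ or in a cell of $I$. As in the proof of~\eqref{eq:corank}, the image of
$\spn Q$ modulo $\sum_{A\in I}U_A$ has dimension at least
$|Q|-\sigma/3-\sigma/3\ge\sigma/3$. For a group consisting of one cell, this follows
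from~\eqref{eq:corank}.

Take the tensor product of these quotient maps, padded with identity maps to a map on
$V^{\otimes\Delta}$. It has rank at least $(\sigma/3)^\Delta$ on
$\spn{N[C']}^{\otimes\Delta}$. By~\eqref{eq:later} it vanishes on
$\spn{N[C'']}^{\otimes\Delta}$ for every later $C''$. So there are at most
$(3K/\sigma)^\Delta$ rounds of this type.

\paragraph*{Rounds of type $(\beta)$.}
Take a maximum double linkage in $C$ and discard the paths that start in $H$. Let $X_1$ be
the set of vertices that still receive two paths. Then
\begin{equation}\label{eq:x1}
 |(X\cap C)\setminus X_1|\le d+\sigma/3\le2d.
\end{equation}
Give the cells distinct rational numbers. By Lemma~\ref{lem:rep}(c) and~\eqref{eq:x1}, the
images of the live sources in $\overline V=V/\spn X$ satisfy the hypothesis of
Lemma~\ref{lem:quad} with $n=4d$. Apply that lemma with $W$ the image of $\spn{N[C']}$. The
weights sum to at most $4d+2r\le6r$, so the grouping rule with $\theta=r/4$ gives at most
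$49$ groups.

For a group $\{A\}$ use the quotient map modulo $U_A$. For each other group use its
quadratic map, which has rank at least $r^2/8\ge(\sigma/3)^2$ on $W\otimes W$. It vanishes
on $U_A\otimes U_A$ for all $A$ in the group, because Lemma~\ref{lem:rep}(a) shows that the
image of $U_A$ in $\overline V$ is spanned by the sources in $A$. Taking the tensor product
and padding as before, we again get at most $(3K/\sigma)^\Delta$ rounds.

\paragraph*{Rounds of type $(\gamma)$.}
Here we associate with the round the space $\spn{N(C')\cap\Sigma}\otimes\spn{N[C']}$. By
the first phase, one cell $A$ contains at least $2\sigma/3$ vertices of $N(C')\cap\Sigma$.
Project the first factor onto the coordinates in $\Sigma\cap A$, and take the second
modulo $U_A$. By~\eqref{eq:corank}, the rank is at least $(2\sigma/3)^2$. If a later $C''$
lies in $A$, then the second map vanishes on $\spn{N[C'']}$ by~\eqref{eq:later}. Otherwise
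$C''$ has no neighbor in $A$, and the first map vanishes on $\spn{N(C'')\cap\Sigma}$. So
there are at most $(3K/\sigma)^2$ rounds of this type.

\paragraph*{Conclusion.}
The second phase adds at most $|\cL|\cdot3(3K/\sigma)^\Delta\cdot3b$ vertices. Since
$b\le K$ and $K/\sigma\ge2$, the size bounds hold for a suitable $c_1$.

At the end, suppose $\df(C')\ge\sigma$. Then $(\alpha)$, $(\beta)$ and $(\gamma)$ all fail.
This gives (ii), the last assertion of the lemma, and $r<d$. Hence
$\dim\spn{C'}<d+|X\cap(C\cup\Sigma)|$, and (iv) follows from Lemma~\ref{lem:rep}(b) and
Menger's theorem. For (iii), define $X_1$ as above, and stop the second path to each vertex
of $X_1\cap C'$ one vertex early. This gives $|X_1\cap C'|$ live vertices of $N[C']$ that
form a linked set together with $X_1\cup(X\cap\Sigma)$. By~\eqref{eq:x1},
$r\ge|X_1\cap C'|-2d$, so $|X\cap C'|\le r+4d\le5d$.
\end{proof}

\section{Counting certified vertices}\label{sec:count}

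We build a rooted tree of zones $\mu=(Y_\mu,b_\mu,\cC_\mu)$. Throughout this section,
budgets and the numbers denoted by $\eta$ are of the form $2^j$ with $j\in\mathbb Z$. The
root has vertex set $V(G)\setminus T$ and contains all certificates; we may assume that
there is one. Its budget is the least power of two that is at least $k$. We give the root
a formal parent $\bot$, with $Y_\bot=V(G)$ and twice the budget of the root. The tree will
have two properties.
\begin{enumerate}[(T1)]
\item If $\nu$ is a child of a zone $\mu$, then $Y_\nu\subseteq Y_\mu$,
$\emptyset\ne\cC_\nu\subseteq\cC_\mu$ and $b_\nu\le b_\mu/2$.
\item Children of a zone that have the same budget have disjoint vertex sets.
\end{enumerate}
If $\rho$ is a proper ancestor of $\mu$, then any certificate of $\mu$ shows that
\begin{equation}\label{eq:young}
 |N(Y_\mu)\cap Y_\rho|\le|X\cap Y_\rho|+|N(Y_\mu)\setminus X|\le2b_\rho.
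\end{equation}
The whole set $N(Y_\mu)$ may be much larger than $b_\mu$. We first show how to ignore the
part of it that was inherited from distant ancestors.

\subsection{Shields}

Fix $\eta$, and consider zones $\mu$ with $b_\mu\ge\eta$. Put
$\sigma_\mu=\eta^4/b_\mu^3\le\eta$. An \emph{$\eta$-shield} for $\mu$ is a set
$S_\mu\subseteq Y_\mu$ with the following property. For every certificate of $\mu$ with
$v\notin S_\mu$, the component of $G[Y_\mu]-S_\mu$ containing $v$ has defect less than
$\sigma_\mu$, or has fewer than $2\sigma_\mu$ live neighbors in $N(Y_\mu)$.

We choose shields from the top down, starting with $S_\bot=\emptyset$. A zone $\mu$ is
\emph{heavy} for a proper ancestor $\rho$ if $|S_\rho\cap Y_\mu|>b_\rho$. The
\emph{anchor} of $\mu$ is the nearest proper ancestor $\rho$, possibly $\bot$, for which
$\mu$ is not heavy. Define
\[
 K_\mu(\eta)=b_\rho,\qquad
 H_\mu(\eta)=N(Y_\mu)\setminus Y_\rho,\qquad
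 Z_\mu(\eta)=(N(Y_\mu)\cap Y_\rho)\cup(S_\rho\cap Y_\mu).
\]
These objects depend only on $\eta$, on $\mu$ and on its ancestors. They are therefore
available when we construct the children of $\mu$.

\begin{lemma}\label{lem:shield}
Write $K=K_\mu(\eta)$, $H=H_\mu(\eta)$ and $Z=Z_\mu(\eta)$. There is a constant $c_2$ such
that the following hold.
\begin{enumerate}[(a)]
\item $|Z|\le3K$. For every certificate of $\mu$ with $v\notin Z$, the component of
$G[Y_\mu]-Z$ containing $v$ has defect less than $\sigma_\mu$, or has fewer than
$\sigma_\mu/4$ live neighbors in $H$.
\item The shield $S_\mu$ can be chosen with $|S_\mu|\le\eta(K/\eta)^{c_2}$.
\item With this choice, at most $(K/\eta)^{c_2}$ descendants of budget at least $\eta$ are
heavy for $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The size bound follows from~\eqref{eq:young}. If $\rho=\bot$, then $H$ is empty.
Otherwise the component lies inside the corresponding component of $G[Y_\rho]-S_\rho$. Now
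use that $H\subseteq N(Y_\rho)$ and $\sigma_\rho\le\sigma_\mu/8$.

(b) Apply Lemma~\ref{lem:refine}, with $\sigma=\sigma_\mu$ and $d=b_\mu$, to the
certificates whose component in (a) has defect at least $\sigma_\mu$. Let $S_\mu$ be the
union of its output with $Z\cap Y_\mu$. This is a shield by (ii), since
$N(Y_\mu)\subseteq H\cup Z$. The size bound follows from $K/\eta\ge2$ and
$K/\sigma_\mu\le(K/\eta)^4$.

(c) By (T1) and (T2), a descendant of $\mu$ that contains a given vertex is determined by
the sequence of budgets on the path to it. So each vertex lies in at most $b_\mu/\eta$
descendants of budget at least $\eta$. Each heavy descendant contains more than $b_\mu$
vertices of $S_\mu$, so there are at most $|S_\mu|/\eta$ of them.
\end{proof}

\subsection{The children of a zone}

Let $\nu=(Y,b,\cC)$ be a zone. We construct its children in stages $i=0,1,\dots$. For a
sufficiently large integer constant $c_3$, put
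\begin{equation}\label{eq:stages}
 \eta_0=\frac b{128},\qquad d_i=8\eta_i,\qquad K_i=K_\nu(\eta_i),\qquad
 M_i=\eta_i\Bigl(\frac{K_i}{\eta_i}\Bigr)^{c_3},\qquad
 \eta_{i+1}=\frac{d_i^2}{M_i}.
\end{equation}
By induction $K_i/\eta_i\ge256$ and $\eta_{i+1}\le d_i/32=\eta_i/4$. We stop after the
first stage with $d_i\le1$.

\begin{lemma}\label{lem:stage}
The stages can be carried out as follows. Stage $0$ creates no children. Stage $i+1$
creates at most $(K_{i+1}/\eta_{i+1})^{c_3}$ children, with disjoint vertex sets and with
budget $8d_i$. After stage $i$ there is a set $S^i\subseteq Y$ with $|S^i|\le M_i$ such
that every certificate of $\nu$ belongs to a child, or has $v\in S^i$, or has
$\df(C_{S^i}(v))<d_i$.
\end{lemma}
\begin{proof}
In stage $0$, take $H=H_\nu(\eta_0)$ and $Z=Z_\nu(\eta_0)$. Apply Lemma~\ref{lem:refine},
with $\sigma=\eta_0$ and $d=b$, to the certificates with $v\notin Z$ and
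$\df(C_Z(v))\ge\eta_0$. Its hypotheses hold by Lemma~\ref{lem:shield}(a). By its last
assertion, we may let $S^0$ be the union of its output with $Z\cap Y$.

In stage $i+1$, write $d=d_i$, $\eta=\eta_{i+1}$, $K=K_{i+1}$, $H=H_\nu(\eta)$ and
$Z_0=S^i\cup Z_\nu(\eta)$. We apply Lemma~\ref{lem:refine} four times with the defect
bound $d$, adding the outputs to obtain $Z_0\subseteq Z_1\subseteq\dots\subseteq Z_4$.
Write $C_j=C_{Z_j}(v)$. We consider only certificates that do not yet belong to a child,
and drop a certificate as soon as $v\in Z_j$ or $\df(C_j)<8\eta$. By
Lemma~\ref{lem:shield}(a), for the remaining ones $C_0$ has fewer than $\eta/4$ live
neighbors in $H$. The four applications give the following for the certificates that are
not dropped.
\begin{enumerate}
\item Use the sets $H$ and $Z_0$, with $\sigma=\eta$. By (iii), $|X\cap C_1|\le5d$.
\item Use $H$ and $Z_1$, with $\sigma=\eta$. By (ii), $C_2$ has fewer than $2\eta$ live
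neighbors in $H'=H\cup Z_1$.
\item Use $H'$ and $Z_2\setminus Z_1$, with $\sigma=6\eta\le d$. We have
$N[C_2]\setminus H'\subseteq C_1$. So by (iv), a set $B$ of fewer than $6d$ vertices
separates $C_3$ from $N(C_2)\setminus H'$ in the graph induced by $N[C_2]\setminus H'$.
\item Use $H'$ and $Z_3\setminus Z_1$, with $\sigma=6\eta$. By (i), $C_3$ belongs to the
list $\cL$ of this application.
\end{enumerate}

For each member $C_3$ of $\cL$ that belongs to a remaining certificate, fix one set $B$ as
in step~3. Take the set of vertices of $C_2\setminus B$ that $B$ separates from
$N(C_2)\setminus H'$ in the graph of that step. It contains $C_3\setminus B$ and has fewer
than $6d$ neighbors in $G-H'$.

We make these sets disjoint by uncrossing. With neighborhoods taken in $G-H'$, any two
sets $U,U'$ satisfy
\[
 |N(U\setminus N[U'])|+|N(U'\setminus N[U])|\le|N(U)|+|N(U')|.
\]
Indeed, a vertex counted on the left lies in $N(U)\cup N(U')$, and one counted twice lies
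in $N(U)\cap N(U')$. So if two of our sets intersect, we can replace one of them, say $U$,
by $U\setminus N[U']$ without increasing its number of neighbors. This removes fewer than
$6d$ vertices from the union of all the sets. The sets only shrink, so each pair is
treated at most once.

Each resulting set $Y'$ lies inside a single set $C_2$. If a remaining certificate has
$v\in Y'$, then by step~2 it satisfies $|N(Y')\setminus X|<6d+2\eta\le8d$. If there are such
certificates, we make $Y'$ a child with these certificates and with budget $8d$. Let
$S^{i+1}$ consist of the vertices of $Y$ that lie in $Z_4$, lie in one of the sets $B$, or
were removed by uncrossing. It has the required property, since $d_{i+1}=8\eta$.

It remains to bound the sizes. By the choice of $\eta$,
\[
 |Z_0|\le M_i+3K=d^2/\eta+3K\le\eta(K/\eta)^3.
\]
The exponent here does not depend on $c_3$. Four applications of Lemma~\ref{lem:refine}
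thus give $|Z_4|\le\eta(K/\eta)^{O(1)}$ and $|\cL|\le(K/\eta)^{O(1)}$, with exponents
depending only on $c_1$. Moreover $|S^{i+1}|\le|Z_4|+6d(|\cL|+|\cL|^2)$ and $d\le K$. So one
constant $c_3$ works for all stages, including stage $0$.
\end{proof}

The budgets $8d_i$ are distinct, greater than one and at most $b/2$. Thus (T1) and (T2)
hold, and the tree is finite.

\subsection{The size of the tree}

A zone can have many children if its anchor is far away. By Lemma~\ref{lem:shield}(c),
this happens rarely.

\begin{lemma}\label{lem:tree}
The tree has $k^{O(1)}$ zones.
\end{lemma}
\begin{proof}
Write $b_\pi^+$ for the budget of the parent of $\pi$. We assign each non-root zone to a
zone $\pi$ that is a proper ancestor of it, so that, for some constant $c_4$,
\begin{equation}\label{eq:charge}
 \text{at most }(b_\pi^+/b)^{c_4}\text{ zones of budget $b$ are assigned to }\pi.
\end{equation}
It suffices to describe each such zone by $O(\log(b_\pi^+/b))$ bits, given $\pi$ and $b$.
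Integers in the descriptions are written in a self-delimiting code.

Let $\nu'$ be a child of $\nu$ created in stage $i+1$, so that its budget is $b=64\eta_i$.
Choose $j\in\{i,i+1\}$ with $K_j$ maximum, and put $\eta=\eta_j$. By~\eqref{eq:stages},
$\eta_i/\eta_{i+1}\le(K_i/\eta_i)^{c_3}$. As $K_j/b\ge4$, we get
\begin{equation}\label{eq:bits}
 \log(K_j/\eta_{i+1})=O(\log(K_j/b)).
\end{equation}
By Lemma~\ref{lem:stage}, $\nu'$ is therefore described by $O(\log(K_j/b))$ bits, given
$\nu$ and $b$.

We now describe $\nu$, taking anchors with respect to $\eta$. Put
$t(\mu)=\log(K_\mu(\eta)/\eta)\ge1$. Let $\mu_0=\nu$, and let $\mu_{l+1}$ be the child of
the anchor of $\mu_l$ on the path towards $\mu_l$. Stop at the first $l$ with
$t(\mu_{l+1})\le2t(\mu_l)$, and put $\pi=\mu_{l+1}$. Such an $l$ exists because $t$ is
bounded. Since $t$ more than doubles in each earlier step,
\[
 \sum_{h=0}^{l+1}t(\mu_h)\le4t(\mu_l)=4\log(b_\pi^+/\eta).
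\]
By the definition of the anchor, each $\mu_h$ equals $\mu_{h+1}$ or is heavy for
$\mu_{h+1}$. By Lemma~\ref{lem:shield}(c), it is described by $O(t(\mu_{h+1}))$ bits, given
$\mu_{h+1}$ and $\eta$. So $O(\log(b_\pi^+/\eta))$ bits describe $\eta$, $l$ and $\nu$,
given $\pi$. Finally, $b_\pi^+\ge K_j$ and $\eta\ge\eta_{i+1}$, so~\eqref{eq:bits} gives
$\log(b_\pi^+/\eta)=O(\log(b_\pi^+/b))$. This proves~\eqref{eq:charge}.

Now let
\[
 \Phi(b)=\sum_{\pi:\,b_\pi=b}(b_\pi^+/b)^{c_4},
\]
which is at least the number of zones of budget $b$. A zone assigned to $\pi$ has a parent
of budget at most $b_\pi$. So for $b$ smaller than the budget of the root,
\eqref{eq:charge} gives
\[
 \Phi(b)\le\sum_{\pi:\,b_\pi>b}\Bigl(\frac{b_\pi^+}b\Bigr)^{c_4}
 \Bigl(\frac{b_\pi}b\Bigr)^{c_4}
 =\sum_{b'>b}\Phi(b')\Bigl(\frac{b'}b\Bigr)^{2c_4}.
\]
Thus the sum of $\Phi(b')\,b'^{\,2c_4}$ over all $b'\ge b$ at most doubles when $b$ is
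halved. It is $k^{O(1)}$ at the budget of the root, and there are $O(\log k)$ budgets, all
at least one. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Follow a certificate down the tree to a zone $(Y,b,\cC)$ in which it belongs to no child.
Let $i$ be the last stage of this zone. The defect is an integer, so Lemma~\ref{lem:stage}
gives $v\in S^i$ or $\df(C_{S^i}(v))=0$. All budgets are at most $4k$, and either $i=0$ or
$\eta_{i-1}>1/8$. By~\eqref{eq:stages}, $\eta_i\ge k^{-O(1)}$ and
$|S^i|\le M_i=k^{O(1)}$. Also $|N(Y)|\le|X|+b\le3k$. By Lemma~\ref{lem:zero}, each zone
accounts for $k^{O(1)}$ certified vertices. Lemma~\ref{lem:tree} completes the proof.
\end{proof}

\section{Mimicking networks and Turing kernels}\label{sec:kernel}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
After a non-terminal $v$ is bypassed, the multicuts are exactly the former multicuts that
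avoid $v$. If $v$ is not certified, then by Lemma~\ref{lem:essential} all minimum multicut
sizes are preserved. Repeat this until every non-terminal of the current graph is
certified. The remaining vertices form a multicut-covering set, and by
Theorem~\ref{thm:cert} there are at most $k+k^{c_0}$ of them.
\end{proof}

Deciding whether a vertex is certified is in NP: a witness consists of $X$ and one family
of paths for each cell. We show that it suffices to ask this question about small graphs.

\begin{lemma}\label{lem:find}
Let $q=(2k)^{c_0}$. If $(G,T)$ has more than $q$ non-terminals, then an uncertified
non-terminal can be found in polynomial time, using queries that ask whether a vertex is
certified in a network of size $k^{O(1)}$.
\end{lemma}
\begin{proof}
We maintain a set $Y\subseteq V(G)\setminus T$ with $|Y|>q$ and $|N(Y)|\le2k$, starting
with $Y=V(G)\setminus T$. Greedily select disjoint connected subsets of $Y$ of size $q+1$,
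called \emph{pieces}, until there are $k^2+1$ of them or no further piece exists.

\paragraph*{Case 1: there are at most $k^2$ pieces.}
Let $U$ be the union of $N(Y)$ and the pieces. Every component of $G[Y]-U$ has at most $q$
vertices. For each pair of vertices of $U$, mark $k$ components adjacent to both, or all
such components if there are fewer.

Suppose an unmarked component contains a vertex with a certificate $(X,v)$. By
Lemma~\ref{lem:local} it has two neighbors in different cells. But $k$ marked components
are adjacent to both, and one of them avoids $X$, a contradiction. So we may return any
vertex of an unmarked component.

If all components are marked, then $|N[Y]|=k^{O(1)}$. By Lemma~\ref{lem:local}, a vertex of
$Y$ that is certified in $(G,T)$ is also certified in $(G[N[Y]],N(Y))$. This network has at
most $q$ certified vertices by Theorem~\ref{thm:cert}, and none if $|N(Y)|<2$. We query all
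vertices of $Y$ and return an uncertified one.

\paragraph*{Case 2: two pieces can be separated.}
Suppose that two pieces are separated in $G$ by a set $B$ of fewer than $k$ vertices that
is disjoint from both. This is tested by maximum flow. The components of $G[Y]-B$ containing
these pieces have no common neighbor outside $B$. So one of them has at most
$|N(Y)|/2+|B|\le2k$ neighbors. It has more than $q$ vertices and is smaller than $Y$. We
replace $Y$ by it and start again.

\paragraph*{Case 3: neither case applies.}
For every certificate, all pieces that avoid $X$ lie in one cell $A$. Choose a vertex $u$
in each piece, and add a sink $u'$ whose in-neighbors are the neighbors of $u$. Consider the
gammoid of this graph with sources $T$. Its rank is at most $k$, and independence is tested
by maximum flow. Repeat the following $k$ times: remove from the set of sinks a maximal
independent subset. Some sink $v'$ remains, and it is spanned by each of the $k$ removed
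sets.

Suppose that $v$ has a certificate $(X,v)$. Since $|X|<k$, one of the removed sets comes
entirely from pieces that avoid $X$, and hence lie in $A$. Every path from $T$ to these
sinks meets $X\cup(T\cap A)$. So this set spans them, and therefore spans $v'$. However, the
paths of the certificate for $A$ show that $X\cup(T\cap A)\cup\{v'\}$ is independent. Thus
$v$ is uncertified, and we return it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turing}]
Bypass the vertex supplied by Lemma~\ref{lem:find}, and repeat until at most $q$
non-terminals remain. As in the proof of Theorem~\ref{thm:cover}, the remaining vertices
form a multicut-covering set. One more NP-query of size $k^{O(1)}$, on the reduced graph,
decides whether given requests have a multicut of a given size.

It remains to express each problem as such a multicut instance, with $k$ polynomial in its
parameter. Let $p$ be the solution size. For \textsc{Vertex Multicut}, let $T$ be the set of
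vertices occurring in requests. If terminals are undeletable, first replace each by $p+1$
twins, and impose every request on all corresponding pairs of twins.

For \textsc{Vertex Multiway Cut} we use the reduction rules of Guillemot~\cite{Guillemot}
and Cygan et al.~\cite{CPPW}, as in~\cite{KW}. In polynomial time they decide the instance,
or produce an equivalent instance $(G',T',p')$ with $p'\le p$ in which the terminals are
non-adjacent, have pairwise disjoint neighborhoods, and satisfy $|N(T')|\le2p$. Take the
network $(G'-T',N(T'))$, with a request between every two neighbors of distinct terminals.

Both problems are NP-complete~\cite{Dahlhaus}, so each query can be translated into an
instance of the problem itself with polynomial overhead.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

All minimum vertex multicuts between $k$ terminals can be preserved on $k^{O(1)}$ vertices,
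and \textsc{Vertex Multiway Cut} has a polynomial Turing kernel. The queries can also be
answered by trying all sets $X$ of fewer than $k$ vertices, so the networks can be computed
without an oracle in time $2^{O(k\log k)}n^{O(1)}$.

The main remaining question is whether \textsc{Vertex Multiway Cut} has a polynomial
many-one kernel. By Theorem~\ref{thm:cert}, the size of mimicking networks is no obstacle.
It would suffice to solve the following search problem in polynomial time: given a network
with sufficiently many non-terminals, polynomial in $k$, find one that is not certified.
We use the oracle because our bound is proved by a greedy choice of certificates, which we
cannot find efficiently.

Our exponent $c$ is very large, and we have not tried to optimize it. It would be
interesting to know whether partitions into many parts require a larger exponent than
partitions into two.

\end{document}
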